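\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{conj}[thmintro]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Parameters of Hecke algebras]{Parameters of Hecke algebras for $p$-adic groups\\ in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

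\begin{abstract}
Let $G$ be a reductive group over a non-archimedean local field. Lusztig conjectured that the affine Hecke algebra of any Bernstein block of $G$ has the parameters of some block of unipotent representations. This was known for most classical groups, and for tame groups whose Weyl group has order prime to $p$. We prove the conjecture for all groups and all fields.

The main step is a tower of wildly ramified base changes, which preserves Harish-Chandra's $\mu$-functions and makes the depth small compared with the absolute ramification index. The problem then moves to a local function field, where Langlands parameters turn it into a classification of coloured affine Dynkin diagrams.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$, whose residue field has $q$ elements and characteristic $p$. A Bernstein block of smooth complex $G$-representations is given by a Levi subgroup $M$ and the set $\mc O$ of unramified twists of a supercuspidal $M$-representation $\sigma$. Solleveld \cite{Sol1} attached to it an affine Hecke algebra $\mc H(\mc O,G)$. Up to a finite twisted extension, this algebra controls the representations of finite length in the block. It is determined by a root datum, with root system $\Sigma_{\mc O}^\vee$, and by real numbers $q_\alpha\geq q_{\alpha*}\geq1$ that locate the reducibility points of parabolic induction. Its labels are defined by
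\[
q^{\lambda(\alpha)}=q_\alpha q_{\alpha*},\qquad q^{\lambda^*(\alpha)}=q_\alpha q_{\alpha*}^{-1}.
\]
The following conjecture is due to Lusztig \cite{Lus4}, and was put in this form in \cite{Sol2}.

\begin{conj}\label{conj}
For every irreducible component of $\Sigma_{\mc O}^\vee$:
\begin{itemize}
\item[(i)] the labels $\lambda(\alpha)$ and $\lambda^*(\alpha)$ are integers;
\item[(ii)] they are the labels of a block of unipotent representations of a simple group.
\end{itemize}
\end{conj}

As in \cite{Sol2}, the simple group in (ii) may be defined over an unramified extension of $F$, which multiplies all labels by one positive integer. Part (i) says that $q_\alpha$ is a power of $q$ when $q_{\alpha*}=1$, and a power of $q^{1/2}$ in general. It is related to a conjecture of Langlands on Plancherel measures, which Shahidi \cite{Sha} proved for generic $\sigma$.

In \cite{Sol2} the conjecture is reduced to simply connected, absolutely simple groups. It is proved there for principal series of quasi-split groups, for type $A$, for the classical groups that are not quaternionic, and for many blocks of exceptional groups. The split group $G_2$ was studied further in \cite{AuXu}. Using the reduction to depth zero of \cite{AFMO}, Ohara \cite{Oha} proved a version of the conjecture for all $G$ that split over a tame extension and whose Weyl group has order prime to $p$. To our knowledge this is the best result so far. Its hypotheses come from the theory of types, and they exclude for instance $E_7$ and $E_8$ with $p\leq7$, and all wildly ramified groups. We remove them.

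\begin{thmintro}\label{thm:B}
\textup{(see Proposition \ref{prop:int} and Theorem \ref{thm:class})}\\
Conjecture \ref{conj} holds for every Bernstein block of every connected reductive group over every non-archimedean local field. On each irreducible component of $\Sigma_{\mc O}^\vee$, the labels are a positive integer multiple of an entry of Table \ref{tab}.
\end{thmintro}

\begin{table}[h]
\caption{Labels, with integers $u\geq u'\geq0$ and $u>0$\label{tab}}
$\begin{array}{cccc}
\Sigma_{\mc O}^\vee & \lambda(\text{long}) & \lambda(\text{short}) & \lambda^*(\text{short})\\
\hline
A_n,D_n,E_n & - & 1 & 1\\
B_n\ (n\geq1) & 1\text{ or }2 & u & u'\\
C_n & u & 1\text{ or }2 & \lambda^*=\lambda\\
B_2 & 3 & 3 & 1\\
B_3 & 4 & 1 & 1\\
F_4 & 1,2\text{ or }4 & 1 & 1\\
F_4 & 1 & 2 & 2\\
G_2 & 1,3\text{ or }9 & 1 & 1\\
G_2 & 1 & 3 & 3
\end{array}$
\end{table}

Every entry comes from a unipotent block in \cite{Lus2,Lus3}; see \cite[Table 1]{Sol2}, and \cite[\S3.2]{Opd} for the classical rows. The two special rows $B_2$ and $B_3$ are missing from \cite[Table 1]{Sol2}, and the first is discarded there as a misprint in \cite[7.31]{Lus2}. Both do occur. By the parameters of finite Hecke algebras in \cite{Lus1}, the cuspidal unipotent representation of type $B_2$ gives exponents $1,3,3$ along the relative affine diagram in $F_4$. The one of type $D_4$ gives $1,4,4,1$ in $E_7$.

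We do not use types. Over a local function field, $\mu$-functions are $\gamma$-factors of Langlands parameters \cite{GaLo}, and the parameters of discrete series are tempered \cite{GHS}. The method of close fields carries a representation from a $p$-adic field to a function field only if its depth is small compared with the valuation of $p$. We arrange this by base change.

\begin{thmintro}\label{thm:C}
\textup{(see Proposition \ref{prop:bc} and Theorem \ref{thm:model})}\\
Let $F$ be a $p$-adic field and let $G$ be simply connected, absolutely simple and not of type ${}^2A_{2n}$. After replacing $q$ by a power, the $\mu$-functions of $\sigma$ are those of a discrete series representation of a smaller or equal Levi subgroup, in the quasi-split group of the same type over a local function field.
\end{thmintro}

Normalize the depth so that $p$ has valuation $1$. For characters, base change along a cyclic extension of degree $p$ with a small break lowers this depth by the valuation of the different. We prove a comparable statement for reductive groups, by means of an explicit measure preserving norm map (Lemma \ref{lem:norm}). This can be seen as a wild counterpart of Kottwitz's base change for unit elements \cite{Kot2}. Base change multiplies a $\mu$-function by twisted factors, and we show that these are trivial for most extensions. The parameter obtained in the end depends on many choices, and we do not claim that it yields a Langlands parameter for $\sigma$.

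Several techniques are borrowed. Section \ref{sec:fun} is a variation on \cite{GHS} and \cite{SaTe}, and Section \ref{sec:close} follows Howe \cite{How} and Ganapathy \cite{Gan}. Paragraph \ref{par:fac} uses the induction of Langlands and Shahidi \cite{Lan,Sha}, and Paragraph \ref{par:tf} uses Labesse's stable base change \cite{Lab2}. The diagrams in Section \ref{sec:par} are modelled on Lusztig's geometric diagrams \cite{Lus2,Lus3}.

\section{Hecke algebras and $\mu$-functions}\label{sec:mu}

We write $G$ for $G(F)$ when the field is clear. Discrete series representations are unitary. For rational functions on a complex torus, $g\approx g'$ means that $g$ and $g'$ have the same divisor.

Let $A_M$ be the split centre of $M$, and let $\Sigma_\red(A_M)$ be the set of its indivisible roots. Each such root $\alpha$ determines a Levi subgroup $M_\alpha\supset M$ of semisimple rank one higher. The torus $Y_M=Z(M^\vee)^{W_F,\circ}$ maps onto the group of unramified characters of $M$, and we write $\pi\chi$ for the twist of $\pi$ by $\chi\in Y_M$. The real form of $\mr{Lie}(Y_M)$ is $\mf a_M^*=X^*(A_M)\otimes\R$. The nonzero weights of $Y_M$ on $\mf g^\vee=\mr{Lie}(G^\vee)$ are positive multiples of the coroots $\alpha^\vee$.

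For $\pi\in\Irr(M)$, let $\mu_\alpha(\pi,\chi)=\mu^{M_\alpha}(\pi\chi)$ be the inverse of the scalar given by composing the two standard intertwining operators \cite[\S IV.3]{Wal1}. It is a rational function on $Y_M$, and it depends only on the cuspidal support of $\pi$. If $\pi$ has the cuspidal support of a representation induced from $\pi_1\in\Irr(M_1)$, then
\begin{equation}\label{eq:mult}
\mu_\alpha(\pi,\chi)\approx\prod\nolimits_{\alpha_1}\mu_{\alpha_1}(\pi_1,\chi)\qquad(\chi\in Y_M),
\end{equation}
where $\alpha_1\in\Sigma_\red(A_{M_1})$ runs over the roots whose restriction to $A_M$ lies in $\R_{>0}\alpha$.

We recall some facts from \cite{Sil} and \cite[\S1]{Sol2}. The $\alpha$ for which $\mu_\alpha(\sigma,\cdot)$ is not constant form a root system $\Sigma_{\mc O,\mu}$. For each of them there is a character $X_\alpha$ of $Y=Y_M$, proportional to $\alpha^\vee$, and the $X_\alpha$ form the root system $\Sigma_{\mc O}^\vee$. With a suitable unitary base point $\sigma\in\mc O$,
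\begin{equation}\label{eq:sil}
\mu_\alpha(\sigma,\cdot)\approx R_{q,a_\alpha,b_\alpha}(X_\alpha),\qquad
R_{q,a,b}(X)=\prod_\pm\frac{(1-X^{\pm1})(1+X^{\pm1})}{(1-q^{-a}X^{\pm1})(1+q^{-b}X^{\pm1})}.
\end{equation}
Here $q_\alpha=q^{a_\alpha}>1$ and $q_{\alpha*}=q^{b_\alpha}$, so $\lambda(\alpha)=a_\alpha+b_\alpha$ and $\lambda^*(\alpha)=a_\alpha-b_\alpha$. We have $b_\alpha=0$ unless $X_\alpha$ is short in a component of type $B_n$ $(n\geq1)$. The poles of \eqref{eq:sil} are the non-unitary points at which induction from $M$ to $M_\alpha$ is reducible. Define $\nu_\alpha\in\R\alpha$ by $\langle X_\alpha,\nu_\alpha\rangle=1$. For unitary $\chi\in Y$ let $a_\alpha(\chi)$ be $a_\alpha$ if $X_\alpha(\chi)=1$, $b_\alpha$ if $X_\alpha(\chi)=-1$, and $0$ otherwise.

We will also use \emph{Heiermann's criterion} \cite[Corollaire 8.7]{Hei}. A supercuspidal representation $\tau$ of a Levi subgroup $H\subset M$ is the cuspidal support of a discrete series of $M$ if and only if it is unitary on $A_M$ and the orders of the poles at $\tau$ of the rank one factors of $\mu^M$ add up to $\dim A_H/A_M$. Zeros count negatively.

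By \cite[\S2]{Sol2} it suffices to prove Theorem \ref{thm:B} for simply connected, absolutely simple groups. Indeed, restriction of scalars multiplies the labels by a positive integer. A central isogeny can only exchange a component $B_n$ with $\lambda^*=0$ and a component $C_n$, and Table \ref{tab} is stable under this exchange. Groups of type ${}^2A_{2n}$ are settled in \cite[\S4.4]{Sol2}.

\emph{From now on $G$ is simply connected, absolutely simple and not of type ${}^2A_{2n}$.} Then $M_\der$ is simply connected and $M/M_\der$ is an induced torus. We denote by $L/F$ the splitting field of the quasi-split inner form $G^*$.

Consider the following data: a real number $Q>1$; a reductive subalgebra $\mf h\subset\mf g^\vee$ containing $\mr{Lie}(Y)$, on which the Killing form is nondegenerate; an $\mf{sl}_2$-triple $(N_0,h,N_0^-)$ in $\mf h^Y$; and a semisimple automorphism $\Phi$ of $\mf h$ that preserves the form, has eigenvalues of absolute value $1$, and fixes $\mr{Lie}(Y)$ and the triple. Let $\mf n_\alpha\subset\mf h$ be the sum of the weight spaces of $Y$ with weights in $\R_{>0}\alpha^\vee$, and put
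\begin{equation}\label{eq:D}
D_\alpha(\chi)=\prod_\pm\frac{\det(1-\Phi\chi Q^{h/2}\mid\mf n_{\pm\alpha})}{\det(1-Q^{-1}\Phi\chi Q^{h/2}\mid\mf n_{\pm\alpha})},\qquad
\mf l_\alpha(\chi)=(\mf n_{-\alpha}\oplus\mf h^Y\oplus\mf n_\alpha)^{\Phi\chi}.
\end{equation}

\begin{defn}
These data are a \emph{model} for $\sigma$ if:
\begin{itemize}
\item[(M1)] $D_\alpha\approx R_{Q,a_\alpha,b_\alpha}(X_\alpha)$ for $\alpha\in\Sigma_{\mc O,\mu}$, and $D_\alpha\approx1$ for all other $\alpha$;
\item[(M2)] if $\alpha\in\Sigma_{\mc O,\mu}$, $\chi$ is unitary and $a_\alpha(\chi)>0$, then $h+2a_\alpha(\chi)\nu_\alpha$ is the neutral element of an $\mf{sl}_2$-triple in $\mf l_\alpha(\chi)$.
\end{itemize}
\end{defn}

Let $V_j$ be the irreducible $SL_2$-module of dimension $j+1$. For unitary $\chi$, decompose $\mf n_\alpha^{\Phi\chi}$ into irreducible $SL_2\times Y$-modules. To a summand $V_j\otimes\beta$ we attach the \emph{tile}
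\[
\langle\beta,\nu_\alpha\rangle^{-1}\,[\,j/2,\ j/2+1\,]\subset\R_{\geq0}.
\]

\begin{lem}\label{lem:tile}
Assume \textup{(M1)}. For $\alpha\in\Sigma_{\mc O,\mu}$ the tiles have disjoint interiors and fill $[0,a_\alpha(\chi)]$. For all other $\alpha$ we have $\mf n_\alpha=0$.
\end{lem}
\begin{proof}
Consider $s\mapsto D_\alpha(\chi Q^{s\nu_\alpha})$ for real $s$. Only the vectors fixed by $\Phi\chi$ produce zeros or poles. The factors from $V_j\otimes\beta$ and its dual telescope, leaving zeros at $s\langle\beta,\nu_\alpha\rangle=\pm j/2$ and poles at $s\langle\beta,\nu_\alpha\rangle=\pm(j/2+1)$. So the number of tiles containing a generic $s>0$ is the number of poles minus the number of zeros to the right of $s$. Now use (M1). For the last claim take any $\nu_\alpha\in\R_{>0}\alpha$, and note that every eigenvector of $\Phi$ and $Y$ in $\mf n_\alpha$ is fixed by $\Phi\chi$ for some unitary $\chi$.
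\end{proof}

\section{Local function fields}\label{sec:fun}

In this section $F$ has characteristic $p$. Genestier and Lafforgue \cite{GeLa} attach to $\pi\in\Irr(M)$ a semisimple parameter $\phi_\pi:W_F\to{}^LM$. It is compatible with parabolic induction, with unramified twists, and with the global parameters of \cite{VLaf}. The semisimplification of a parameter $\phi:W_F\times SL_2(\C)\to{}^LM$ sends Frobenius to $\phi(\mr{Frob})q^{h/2}$, where $h$ is the neutral element of the $SL_2$. We call $\phi$ tempered if it is bounded on $W_F$.

The next result is \cite[Theorem 1.2]{GHS} when $p>3$. We need it for all $p$.

\begin{prop}\label{prop:temp}
If $\delta$ is a discrete series of $M$, then $\phi_\delta$ is the semisimplification of a tempered parameter.
\end{prop}
\begin{proof}
Extend $M$ to a global function field $k$ with $k_v=F$, as in \cite{GaLo}. Choose three other places $u,u_1,u_2$ at which $M$ splits. Let $P$ be the Poincar\'e series of the following adelic function. At $v$ it is the idempotent of a compact open subgroup that fixes a nonzero vector of $\delta$. At $u$ it is the unit of the spherical Hecke algebra, at $u_1$ a nonzero supercusp form, and at $u_2$ the idempotent of a small compact open subgroup $J$. Elsewhere we take fixed idempotents. Then $P$ is cuspidal and square-integrable.

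The Bernstein centres at $v$ and $u$ act on $P$. Thus $P/\|P\|$ has a spectral measure, which is a probability measure on a fixed compact set of infinitesimal characters. Its support lies in the closure of the set of those that come from unitary cuspidal automorphic representations. For fixed central $z$, the product $\langle zP,P\rangle$ is the sum over $M(k)$ of a compactly supported function, and only the identity contributes once $J$ is small. By Stone--Weierstrass, as $J$ shrinks the spectral measures converge to the one given by the Plancherel measure of $M(k_v)\times M(k_u)$. Hence there are unitary cuspidal representations $\Pi_n$ whose infinitesimal characters at $v$ tend to that of $\delta$, and whose Satake parameters at $u$ tend to a bounded one.

Let $\rho_n$ be a semisimple global parameter of $\Pi_n$ \cite{VLaf}, with $\overline{\mathbb Q}_\ell$ identified with $\C$. By \cite{LLaf}, each irreducible constituent of $\rho_n$ in a representation of ${}^LM$ is pure of some real weight. The grading by weights respects tensor products. So $\rho_n=\rho_n^0|\cdot|^{\nu_n}$, where $\nu_n$ is a real cocharacter that commutes with $\rho_n$ and $\rho_n^0$ is pure of weight $0$. By \cite[1.8.4]{Del1} the local parameters of $\rho_n^0$ are tempered; compare \cite[Lemma 11.4]{SaTe}. Looking at $u$, we find that $\nu_n\to0$ up to conjugacy. Looking at $v$, we find that $\phi_\delta$ is a limit of semisimplifications of tempered parameters with the same restriction to inertia. These form a compact set: there are finitely many classes of $SL_2$ in the centralizer of inertia, and for each of them Frobenius can be conjugated into a compact set.
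\end{proof}

Let $\phi$ be a tempered parameter as in Proposition \ref{prop:temp}. We take $Q=q$, $\mf h=(\mf g^\vee)^{\phi(I_F)}$, $\Phi=\mr{Ad}\,\phi(\mr{Frob})$, and the triple given by $\phi|_{SL_2}$.

\begin{prop}\label{prop:fun}
\textup{(a)} $\mu_\alpha(\delta,\cdot)\approx D_\alpha$ for all $\alpha\in\Sigma_\red(A_M)$.

\textup{(b)} Suppose that $\mu_\alpha(\delta,\cdot)$ has a simple pole at $\chi q^\nu$, with $\chi$ unitary and $\nu\in\R\alpha$. Then $h+2\nu$ is the neutral element of an $\mf{sl}_2$-triple in $\mf l_\alpha(\chi)$.
\end{prop}
\begin{proof}
(a) Let $r$ be the representation of ${}^LM$ on the weight spaces in $\mf g^\vee$ with weights in $\R_{>0}\alpha^\vee$. By \cite[Theorem 6.1 and Corollary 6.4]{GaLo} and local-global compatibility, $\mu_\alpha(\delta,\chi)$ is the product of the $\gamma$-factors at $0$ of $r\circ\phi_{\delta\chi}$ and its dual. The $\epsilon$-factors are monomials, and the $L$-factors give \eqref{eq:D}.

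(b) By \eqref{eq:mult} and Heiermann's criterion, applied to $M$ and to $M_\alpha$, the cuspidal support of $\delta\chi q^\nu$ is that of a discrete series of $M_\alpha$. So $\phi_\delta\chi q^\nu$ is the semisimplification of a tempered parameter $\phi'$ for $M_\alpha$. Polar decomposition shows that $\phi'$ agrees with $\phi\chi$ on $W_F$ and has neutral element $h+2\nu$. Its $SL_2$ therefore lies in $\mf l_\alpha(\chi)$.
\end{proof}

\section{Close fields}\label{sec:close}

From here through Section \ref{sec:bc}, $F$ is a $p$-adic field. All valuations are normalized by $v(p)=1$, so a uniformizer of $F$ has valuation $1/e_F$. Moy--Prasad filtrations and depths are normalized accordingly. We write $\mf d_{E/F}$ for the different.

For quasi-split $G$, the relative root system is reduced. The root subgroups are additive groups of subfields $L_a\subset L$, and the maximal torus is a product of groups $L_a^\times$. Let $o$ be the point of the building given by a pinning.

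We need a form of Kazhdan's isomorphism in which the required closeness is under control. For split groups a sharp version is in \cite{Gan}.

\begin{prop}\label{prop:close}
There is $\rho_0\in(0,1)$, depending only on the type of $G$, with the following property. Let $G$ be quasi-split and let $\delta$ be a discrete series of $M$. Suppose that $1/e_F$, $v(\mf d_{L/F})$ and the depth of $\delta$ are at most $\rho_0$. Then there are a local function field $F'$ with the same residue field, a quasi-split $F'$-group $G'$ of the same type, and a discrete series $\delta'$ of the corresponding Levi subgroup, such that $\mu_\alpha(\delta,\cdot)\approx\mu_\alpha(\delta',\cdot)$ for all $\alpha$.
\end{prop}
\begin{proof}
The letter $C$ denotes constants that depend only on the type of $G$. Put $F'=\mathbb F_q((t))$ with $v(t)=1/e_F$, so that $\mf o_F/p\cong\mf o_{F'}/t^{e_F}$. By \cite{Del2}, $L$ corresponds to an extension $L'/F'$ with the same Galois group, and $\mf o_L$ and $\mf o_{L'}$ are equivariantly isomorphic modulo elements of valuation $\geq1/2$. This defines $G'$.

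Fix an alcove with vertex $o$, a point $x$ in it, and its Iwahori subgroup $I$. Put $K=G_{x,r}$, where $r\in e_F^{-1}\Z$ satisfies $\mr{depth}(\delta)+2/e_F\leq r\leq4\rho_0$. For a semistandard Levi subgroup $H$ put $I_H=I\cap H$ and $K_H=K\cap H$. Every representation of $H$ of depth at most that of $\delta$ has $K_H$-fixed vectors. The Iwahori--Weyl group of $H$ is the semidirect product of an affine Weyl group and the lattice $\Omega=H/H^1$. Write $\mc H=\mc H(H,K_H)=\bigoplus_w\mc H_w$, where $\mc H_w$ is spanned by the characteristic functions $T_g$ of the sets $K_HgK_H\subset I_HwI_H$. With $\mr{vol}(K_H)=1$ we have $T_gT_{g'}=T_{gg'}$ whenever the lengths add, because $[K_HgK_H:K_H]=[I_HgI_H:I_H]$.

\emph{Step 1: a presentation.} Call the simple reflections, a basis of $\Omega$ and the inverses of that basis \emph{letters}. Let $B$ be a finite set that contains all words of at most two letters and all finite dihedral groups generated by two simple reflections. Let $\mc A$ be the algebra generated by the spaces $\mc H_w$ with $w\in B$, subject to all linear relations between these elements and their pairwise products that hold in $\mc H$. We claim that $\mc A=\mc H$.

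For any $w$, let $\mc A_w$ be the product of the spaces attached to the letters of a reduced word for $w$. By the braid relations and the relations involving $\Omega$, it does not depend on the word. By the quadratic relations, $\mc A=\sum_w\mc A_w$. Choose representatives $n_1,\dots,n_k$ of the letters and put $n=n_1\cdots n_k$. An element $u\in I_H\cap nI_Hn^{-1}$ fixes the gallery of the word, so
\[
T_uT_{n_1}\cdots T_{n_k}=T_{n_1}\cdots T_{n_k}T_{n^{-1}un}\quad\text{in }\mc A.
\]
The same holds for each initial subword $n'$. If $n_j$ is the next letter, then $I_H=(I_H\cap n'^{-1}I_Hn')(I_H\cap n_jI_Hn_j^{-1})$. Hence $\mc A_w$ is spanned by the elements $T_iT_{n_1}\cdots T_{n_k}T_{i'}$ with $i,i'\in I_H$. By the displayed identity such an element depends only on $K_Hini'K_H$. So $\mc A_w\to\mc H_w$ is bijective, which proves the claim.

\emph{Step 2: the isomorphism.} Embed the split form of $G$ in $SL_N$ over $\Z$, so that $G(F)\subset SL_N(L)$. For $B$ depending only on the type of $G$, all group elements that occur in the relations are products of at most $C$ elements of root subgroups and of the groups $L_a^\times$, with matrix entries of valuation $\geq-C/e_F$. Transferring the factors one by one gives each such element $g$ a partner $g'\in G'(F')$, and conversely. The matrices of $g$ and $g'$ correspond up to valuation $1/2-C/e_F$. The same holds for products of a bounded number of partners and their inverses.

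Choose $\rho_0$ so small that this precision is at least $1/4$ and $K\supset G_{o,1/8}$. Then such a product lies in $K$ if and only if its partner lies in $K'$. So partners give a bijection on the relevant cosets that preserves the structure constants. By Step 1 we get isomorphisms $\mc H(H,K_H)\cong\mc H(H',K_{H'})$, which respect the gradings by $\Omega$.

\emph{Step 3: Jacquet modules.} Let $H_1$ be the Levi factor of a semistandard parabolic subgroup of $H$, and let $z\in A_{H_1}$ be strongly positive. For admissible $V$, the $K_{H_1}$-invariants of the Jacquet module are the localization of $V^{K_H}$ at $T_z$. For positive $g\in H_1$, the action of $T_g$ on them is induced by $T_g\in\mc H$, up to the modular character \cite{Bus}. The letters for $H_1$ become positive after multiplication by $z^C$. If $B$ is taken large enough, still depending only on the type of $G$, our isomorphisms therefore commute with Jacquet functors.

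\emph{Step 4: conclusion.} Let $(H,\tau)$ be the cuspidal support of $\delta$, and let $\tau'$ correspond to $\tau$. By the Iwasawa decomposition, the image in $H_1'$ of the intersection of a conjugate of $K_{H'}$ with the parabolic subgroup is conjugate to $K_{H_1'}$. So a nonzero Jacquet module of $\tau'$ would have $K_{H_1'}$-fixed vectors, and Step 3 shows that $\tau'$ is supercuspidal. Unramified twists correspond, and so do the absolute values of central characters.

Let $\alpha$ be a root of $A_H$. If $H_\alpha$ contains no reflection $s_\alpha$, both $\mu$-functions are constant. Otherwise the representation of $H_\alpha$ induced from $\tau\chi$ is reducible if and only if some irreducible representation has Jacquet module $\tau\chi$. Since $s_\alpha(K_H)$ is $H$-conjugate to $K_H$, both $\tau\chi$ and $s_\alpha(\tau\chi)$ have $K_H$-fixed vectors, and likewise over $F'$. So the reducibility points for $\tau$ and $\tau'$ agree. The divisor of \eqref{eq:sil} is determined by its poles, hence $\mu_\alpha(\tau,\cdot)\approx\mu_\alpha(\tau',\cdot)$. By Heiermann's criterion $\tau'$ is the cuspidal support of a discrete series $\delta'$, and \eqref{eq:mult} finishes the proof.
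\end{proof}

\section{Base change}\label{sec:bc}

Choose a number field $k$ with exactly one place $v$ above $p$, such that $k_v=F$. Choose a Galois extension of $k$ with one place above $v$ and completion $L$ there. This extends $G^*$ and its standard Levi subgroups to $k$. A pair $(G,M)$ extends to an inner form of the global pair $(G^*,M^*)$, because $H^1(k,M^*/Z(G^*))\to H^1(F,M^*/Z(G^*))$ is onto; see \cite[\S2]{Kot1}.

An automorphic representation of $M$ is a constituent of a representation induced from a twist of a cuspidal one. Every $\pi\in\Irr(M(F))$ is the component at $v$ of such a representation: globalize its cuspidal support with a Poincar\'e series.

\subsection{Factorization of $\mu$-functions}\label{par:fac}\

Call a meromorphic function of $s$ \emph{negligible} if it is a finite product of rational functions of $\ell^{-s}$, for primes $\ell\neq p$, and of functions whose zeros and poles lie in a horizontal strip. A negligible function has only finitely many zeros and poles in each progression $s_0+2\pi i\Z/\log p$. So if $\Lambda$ is the product of a rational function of $p^{-s}$ and a negligible function, the divisor of the first factor is determined by $\Lambda$. We call that factor the \emph{$v$-part} of $\Lambda$.

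For a nonzero weight $\beta$ of $Y$, let $r_\beta$ be the representation of ${}^LM$ on $\mf g^\vee_\beta$. For an automorphic representation $\Pi$ of $M$, a unitary Hecke character $\xi$ and a large finite set $S$ of places, put
\[
\Lambda^S_\beta(s,\Pi,\xi)=\frac{L^S(s,\Pi,r_\beta\otimes\xi)\,L^S(-s,\Pi,r_\beta^\vee\otimes\xi^{-1})}{L^S(1+s,\Pi,r_\beta\otimes\xi)\,L^S(1-s,\Pi,r_\beta^\vee\otimes\xi^{-1})}.
\]
These $L$-functions are meromorphic \cite{Lan}. The functional equation of the global intertwining operators says that the product of the local $\mu$-functions over $S$ is a constant times the product of the $\Lambda_\beta^S$, over the weights in the relevant nilradical and at the corresponding arguments. Archimedean $\mu$-functions are quotients of $\Gamma$-functions, so they are negligible. Hence, whether or not $G$ is quasi-split,
\begin{equation}\label{eq:sat}
\text{the divisors of the $\mu_\alpha(\Pi_v,\cdot)$ depend only on the Satake parameters of $\Pi$ outside $S$.}
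\end{equation}

\begin{lem}\label{lem:m}
Let $G$ be quasi-split. For $\pi\in\Irr(M)$ and a unitary character $\xi$ of $F^\times$ there are rational functions $m_\beta(\pi,\xi;z)$ with the following properties.
\begin{itemize}
\item[(a)] $m_\beta(\Pi_v,\xi_v;q^{-s})$ is the $v$-part of $\Lambda_\beta^S(s,\Pi,\xi)$.
\item[(b)] $m_\beta(\pi\chi,\xi;z)\approx m_\beta(\pi,\xi;\beta(\chi)z)$, and twisting $\xi$ by $|\cdot|^{it}$ multiplies $z$ by $q^{-it}$. Moreover
\[
\mu_\alpha(\pi,\chi)\approx\prod\nolimits_{\beta\in\R_{>0}\alpha^\vee}m_\beta(\pi,1;\beta(\chi)).
\]
\item[(c)] In the situation of \eqref{eq:mult}, $m_\beta(\pi,\xi;z)\approx\prod m_{\beta_1}(\pi_1,\xi;z)$, where $\beta_1$ runs over the weights of $Y_{M_1}$ that restrict to $\beta$.
\item[(d)] The number of zeros and poles in $\C^\times$ is bounded in terms of the type of $G$. For unitary $\pi$, the divisor is invariant under $z\mapsto1/\bar z$.
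\end{itemize}
\end{lem}
\begin{proof}
Let $G_\beta^\vee\supset M^\vee$ be the connected subgroup of $G^\vee$ with Lie algebra $\bigoplus_{j\in\Z}\mf g^\vee_{j\beta}$. Form $G_\beta^\vee\rtimes\C^\times$, where $z\in\C^\times$ acts on $\mf g^\vee_{j\beta}$ by $z^j$. As $G$ is not of type ${}^2A_{2n}$, a Galois element that fixes a root acts trivially on its root space. So the Galois action preserves a pinning of $G_\beta^\vee$ which extends that of $M^\vee$. Thus $G_\beta^\vee\rtimes\C^\times$ is dual to a quasi-split group with a parabolic subgroup whose Levi factor is $M\times GL_1$. Let $\mu_\beta^+$ be the $\mu$-function of that parabolic subgroup, and define by downward induction
\[
m_\beta(\pi,\xi;q^{-s})=\mu_\beta^+(\pi\boxtimes\xi|\cdot|^s)\prod\nolimits_{j\geq2}m_{j\beta}(\pi,\xi^j;q^{-js})^{-1}.
\]
The global functional equation for this group involves $\prod_{j\geq1}\Lambda^S_{j\beta}(js,\Pi,\xi^j)$, and (a) follows by induction. Parts (b) and (c) follow from (a) by globalizing $\pi$ or $\pi_1$, since the corresponding identities hold for the $\Lambda^S_\beta$.

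The functions $\mu_\beta^+$ have the symmetry in (d). Each is a product of a bounded number of factors of the form \eqref{eq:sil}. An unramified character that fixes a supercuspidal representation is trivial on the split centre, so the root datum allows only finitely many characters $X_\alpha$. This gives the bound.
\end{proof}

\subsection{A norm map near the identity}\

Let $E/F$ be cyclic of degree $n$, contained in a cyclic extension $\tilde E/F$ of degree $nm$. Let $\theta$ generate $\mr{Gal}(\tilde E/F)$. Take $r\in e_F^{-1}\Z$ and put
\[
s=r-v(\mf d_{E/F}),\qquad d=v(\mf d_{\tilde E/F}).
\]
The \emph{level} of a matrix $g$ is $v(g-1)$. We assume:
\begin{equation}\label{eq:hyp}
s>3d,\text{ and the $m$-th power of a matrix of level $\geq s$ has level $>d+1$.}
\end{equation}
For a given $E$, this holds with $m=1$ for all large $r$. If $\mc G\subset GL_N$ is a smooth affine $\mf o_F$-model of $M$, let $\mc G(E)_s$ and $\mc G(F)_r$ be its congruence subgroups of the indicated levels. The norm of $g\in M(E)$ is $Ng=g\,\theta(g)\cdots\theta^{n-1}(g)$.

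\begin{lem}\label{lem:norm}
For each $\mc G$ there is a continuous map $\mc N_{\mc G}:\mc G(E)_s\to\mc G(F)_r$ such that:
\begin{itemize}
\item[(a)] $\mc N_{\mc G}(g)$ is conjugate to $Ng$ under $M(\tilde E)$;
\item[(b)] $\mc N_{\mc G}$ sends the Haar probability measure to the Haar probability measure;
\item[(c)] $\mc N_{\mc G}(g)$ and $\mc N_{\mc G'}(g')$ are conjugate in $M(F)$ if and only if $g$ and $g'$ are $\theta$-conjugate in $M(E)$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $c\in\tilde E$ with trace $1$ over $F$ and $v(c)\geq-d$. Let $\mc R$ be a ring of restricted power series over $\mf o_F$, with the Gauss valuation, and put $\tilde{\mc R}=\mc R\otimes\mf o_{\tilde E}$.

First we show that a cocycle $(z_\gamma)$ of $\mr{Gal}(\tilde E/F)$ in $\mc G(\tilde{\mc R})$ of level $u>2d$ is the coboundary of an element of level $\geq u-d$. Modulo valuation $2u$, the matrices $z_\gamma-1$ form an additive cocycle in $\mr{Lie}(\mc G)\otimes\tilde{\mc R}$. Put $b=\sum_\gamma\gamma(c)(z_\gamma-1)$. Then $v(b)\geq u-d$, and $z_\gamma-1\equiv b-\gamma(b)$ modulo valuation $2u-d$. By smoothness some $y_1\in\mc G(\tilde{\mc R})$ is congruent to $1+b$ modulo valuation $2u-2d$. The cocycle $y_1^{-1}z_\gamma\gamma(y_1)$ has level $\geq2u-2d>u$. Iteration gives a convergent product, as required.

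Now let $g\in\mc G(\mc R\otimes\mf o_E)$ have level $\geq s$, and compute in $\mc G(\tilde{\mc R})\rtimes\langle\theta\rangle$. The element $g\theta$ commutes with $Ng$, and $(g\theta)^{nm}=(Ng)^m$. By \eqref{eq:hyp}, $Z=\log((Ng)^m)$ and $\exp(cZ)$ are defined, and $\exp(cZ)$ has level $\geq s-d$. Conjugation by $g\theta$ sends $\exp(cZ)$ to $\exp(\theta(c)Z)$. Therefore
\[
\Delta=\exp(-cZ)\,g\theta\quad\text{satisfies}\quad\Delta^{nm}=\exp(-Z)(Ng)^m=1,
\]
and $\Delta$ commutes with $Ng$. So $\Delta$ defines a cocycle of level $\geq s-d>2d$, and $\Delta=y\theta y^{-1}$ with $y$ of level $\geq s-2d$. The element $\mc N(g)=y^{-1}(Ng)y$ commutes with $\theta$, hence lies in $\mc G(\mc R)$. Moreover
\begin{equation}\label{eq:lin}
\mc N(g)-1\equiv\mr{Tr}_{E/F}(g-1)\quad\text{modulo valuation }2s-2d,
\end{equation}
and $2s-2d>s+d\geq r$.

Let $\mf a\subset\mf o_E$ and $\mf b\subset\mf o_F$ be the ideals of valuation $s$ and $r$, so that $\mr{Tr}(\mf a)=\mf b$. By smoothness, power series charts identify $\mc G(E)_s$ with $\mr{Lie}(\mc G)\otimes\mf a$ and $\mc G(F)_r$ with $\mr{Lie}(\mc G)\otimes\mf b$, and they preserve Haar measures. Apply the construction to the universal point $g$ of the first chart. We obtain a map $\mc N_{\mc G}$ given by restricted power series, which satisfies (a). By \eqref{eq:lin} its reduction modulo a uniformizer of $F$ is the surjective linear map induced by the trace. Hensel's lemma then gives (b).

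For (c), note that $\Delta$ does not depend on $\mc G$. If $w\in M(E)$ conjugates $g\theta$ to $g'\theta$, then it conjugates $(Ng,\Delta)$ to $(Ng',\Delta')$. So $y'^{-1}wy$ lies in $M(F)$ and conjugates $\mc N(g)$ to $\mc N(g')$. Conversely, if $\mc N(g)$ and $\mc N(g')$ are conjugate in $M(F)$, then some $w\in M(\tilde E)$ conjugates $(Ng,\Delta)$ to $(Ng',\Delta')$, and hence $g\theta$ to $g'\theta$. Taking $n$-th powers shows that $w$ commutes with $\theta^n$, so $w\in M(E)$.
\end{proof}

\subsection{Transfer of discrete series}\label{par:tf}\

We treat two cases together.
\begin{itemize}
\item[(I)] $G$ is arbitrary, $E=F$ and $\theta=1$.
\item[(II)] $G=G^*$, and $E/F$ is cyclic of prime degree $n$ and not contained in $L$. Here $\theta$ generates $\mr{Gal}(E/F)$, $\eta$ generates the characters of $F^\times/N(E^\times)$, and $\mc E$ is a finite set of characters of $F^\times$ of finite order.
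\end{itemize}

\begin{prop}\label{prop:bc}
Let $\delta$ be a discrete series of $M(F)$. There exist $\pi\in\Irr(M^*(E))$, a standard Levi subgroup $M_1\subset M^*$, a discrete series $\delta_1$ of $M_1(E)$ and $\omega\in M^*(E)\theta$, with the following properties.
\begin{itemize}
\item[(a)] $\pi$ has the cuspidal support of the representation induced from $\delta_1$. The element $\omega$ normalizes $M_1$ and fixes $\delta_1$, and its fixed space in $\mf a_{M_1}^*$ is $\mf a_M^*$.
\item[(b)] In case \textup{(I)}, $\mu_\alpha(\pi,\cdot)\approx\mu_\alpha(\delta,\cdot)$ for all $\alpha$. In case \textup{(II)}, for all $\beta$ and all $\xi\in\mc E$,
\[
m_\beta(\pi,\xi\circ N;z^{f_{E/F}})\approx\prod\nolimits_{j=0}^{n-1}m_\beta(\delta,\xi\eta^j;z),
\]
where $f_{E/F}$ is the residue degree.
\item[(c)] In case \textup{(II)}, if a given $r\geq\mr{depth}(\delta)$ satisfies \eqref{eq:hyp}, we can arrange that
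\[
\mr{depth}(\delta_1)\leq r-v(\mf d_{E/F})+v(\mf d_{L/F})+2/e_F.
\]
\end{itemize}
\end{prop}
\begin{proof}
Test functions on $M$ and on $M^*(E)\theta$ are said to \emph{match} if their stable orbital integrals agree at all strongly regular stable classes. By the Weyl integration formula this means, up to a constant fixed by the measures, that they have the same direct image on the Steinberg quotient of $M^*$. On the twisted side the map to the Steinberg quotient is given by the norm.

\emph{Step 1: the functions at $v$.} Take $r\in e_F^{-1}\Z$ with $r\geq\mr{depth}(\delta)$, satisfying \eqref{eq:hyp} in case (II). Let $x$ run over the facets of an alcove of $M$, with vertex $o$ in case (II). With $e(J)$ the Haar probability measure of $J$, put
\[
f=\sum\nolimits_x(-1)^{\dim x}\,\mr{vol}(M_{x,0})^{-1}\,e(M_{x,r+}).
\]
On representations of depth $>r$ the trace of $f$ is zero. For depth $\leq r$, the Schneider--Stuhler complex formed with the groups $M_{x,r+}$ is a resolution \cite{ScSt,BKV,BeSa}. So $\tr\pi'(f)$ is the value at $1$ of an Euler--Poincar\'e function of $\pi'|_{M^1}$. By \cite[\S III.4]{ScSt} it vanishes if $\pi'$ is properly induced, and it is a positive multiple of the formal degree if $\pi'$ is a discrete series. In particular $f$ is cuspidal: its orbital integrals vanish at the regular non-elliptic elements \cite{Kaz}.

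In case (I), there is a cuspidal function $\varphi$ on $M^*(F)$ that matches $f$, by \cite{Wal2} and \cite[Proposition 3.5]{Art2}.

In case (II), let $\mc G_x$ be the smooth model of $M$ with $\mc G_x(\mf o_F)=M_{x,0+}$ \cite{Yu}. Then $\mc G_x(F)_r=M_{x,r+}$, and we put
\[
\varphi=\sum\nolimits_x(-1)^{\dim x}\,\mr{vol}(M_{x,0})^{-1}\,e(\mc G_x(E)_s)\,\theta.
\]
By Lemma \ref{lem:norm}, $\varphi$ matches $f$. Twisted characters are locally integrable \cite{Clo1}. By Lemma \ref{lem:norm}(c), such a character $\Theta$ can be written on the groups $\mc G_x(E)_s$ as $\Theta^\flat\circ\mc N_{\mc G_x}$, for a single class function $\Theta^\flat$ on $M(F)$. Then $\Theta(\varphi)=\int\Theta^\flat f$. So in both cases:
\begin{equation}\label{eq:ell}
\text{a (twisted) character that vanishes on the elliptic set vanishes on $\varphi$.}
\end{equation}

In case (II), the big cell of $\mc G_x$ is a product of groups $1+\mf p_{L_a}$ and of fractional ideals of the fields $L_a$. Each of these ideals contains all elements of valuation $\geq2/e_F$. Since $\mf d_{L_a/F}\,\mf o_{L_aE}\subset\mf o_{L_a}\otimes\mf o_E$, we obtain
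\begin{equation}\label{eq:depth}
\mc G_x(E)_s\supset M(E)_{o,s'},\qquad s'=s+v(\mf d_{L/F})+2/e_F.
\end{equation}

For $\pi'\in\Irr(M(F))$, let $\mc I(\pi')$ be the family of divisors on the right hand side of (b), with $\pi'$ in place of $\delta$. Say that $\pi'$ is \emph{like} $\delta$ if $\mc I(\pi'\chi)=\mc I(\delta)$ for some $\chi\in Y$. As $f$ is cuspidal, the infinitesimal characters of the $\pi'$ with $\tr\pi'(f)\neq0$ lie in finitely many $Y$-orbits \cite{BDK}. These orbits are closed. So some element of the Bernstein centre equals $1$ on the orbits that are like $\delta$ and $0$ on the others. Let $f^\natural$ be its product with $f$. Then $\tr\pi'(f^\natural)=\tr\pi'(f)$ if $\pi'$ is like $\delta$, and $\tr\pi'(f^\natural)=0$ otherwise.

In the Plancherel formula for $f^\natural(1)$ only discrete series contribute. All contributions are nonnegative and that of $\delta$ is positive, so $f^\natural(1)>0$. Evaluation at $1$ is a stable distribution \cite{Kot3}. Hence $f^\natural$ has nonzero stable orbital integrals at strongly regular classes arbitrarily close to $1$. In case (II) such classes consist of $n$-th powers, so they are norms.

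\emph{Step 2: the functions at the other places.} In case (I) put $k'=k$. In case (II) choose a cyclic extension $k'/k$ of degree $n$ with $k'_v=E$, in which the archimedean places split. Choose finite places $u_1,u_2\neq v$ that split in $k'$ and at which $M$ splits. Let $f_{u_1}$ be a supercusp form with $f_{u_1}(1)\neq0$.

By weak approximation there is a strongly regular $g$, in $M(k)$ in case (I) and in $M(k')\theta$ in case (II), whose stable class $\gamma$ has the following properties. The stable orbital integrals of $f^\natural$ and of $f_{u_1}$ at $\gamma$ are nonzero, and $\gamma$ is elliptic at $u_2$. Let $S$ be a finite set of places, containing $v,u_1,u_2$, outside which everything is unramified and $g$ is integral.

At each $u\in S\setminus\{v,u_1,u_2\}$ take a nonnegative function that is nonzero at $g$ and has small regular support, together with a matching function on the other side. The latter exists because every rational regular point of the Steinberg quotient comes from $M^*(k_u)$. At $u_2$ take a nonnegative function supported on the strongly regular elliptic set near $\gamma$, with orbital integrals that are nonzero at $\gamma$ and constant on stable classes. At $u_1$ and $u_2$, the matching function is the same function at one place of $k'$, times small idempotents at the other places. Outside $S$ we take spherical functions, which match under the base change homomorphism by the fundamental lemma \cite{Clo2,Lab1}.

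For such functions the simple trace formula applies on both sides \cite[\S I.2]{ArCl}, and only cuspidal representations and strongly regular elliptic classes occur in it. The function at $u_2$ has vanishing $\kappa$-orbital integrals for all $\kappa\neq1$. By the stabilization of the elliptic terms (\cite{Kot1}, \cite[\S6.4]{KoSh}, \cite[Th\'eor\`eme 4.3.4]{Lab2}), each trace is therefore a nonzero constant times the sum, over the rational stable classes, of the global stable orbital integrals. The constants do not depend on the functions.

Only finitely many rational stable classes meet a compact set. So after shrinking the support at $u_2$ we may assume the following: with $f^\natural$ at $v$ and the unit elements outside $S$, only $\gamma$ contributes. The cuspidal trace of this function on $M$ is then nonzero.

\emph{Step 3: comparison.} Partition the cuspidal representations of $M$ that are unramified outside $S$ according to the base change to $k'$ of their Satake parameters. By \eqref{eq:sat} or Lemma \ref{lem:m}(a), $\mc I(\Pi_v)$ is constant on each class. By Step 2, some class contributes a nonzero amount to the trace with $f^\natural$ at $v$. Its members are like $\delta$ at $v$, so the contribution does not change when we replace $f^\natural$ by $f$.

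With $f$ and $\varphi$ at $v$, the two traces agree up to a fixed constant, for all spherical functions outside $S$. By linear independence of the unitary characters of the spherical Hecke algebra, this identity holds class by class. So there is a $\theta$-stable unitary cuspidal representation $\Pi'$ of $M^*$ over $k'$, with the Satake parameters of our class, such that the twisted character of $\pi=\Pi'_v$ is nonzero on $\varphi$.

In case (II), extend $\xi$ to a Hecke character, extend $\eta$ to a character attached to $k'/k$, and enlarge $S$. Then $\Lambda_\beta^S(s,\Pi',\xi\circ N)=\prod_j\Lambda_\beta^S(s,\Pi,\xi\eta^j)$ for every $\Pi$ in the class. Taking $v$-parts gives (b) up to an unramified twist of $\pi$. In case (I) we use \eqref{eq:sat} instead. All the divisors are symmetric as in Lemma \ref{lem:m}(d), so the twist can be taken unitary. We absorb it into $\pi$, which does not affect the nonvanishing on $\varphi$. By \eqref{eq:depth}, $\mr{depth}(\pi)\leq s'$ in case (II).

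\emph{Step 4: ellipticity.} By \eqref{eq:ell}, the twisted character of $\pi$ is nonzero on the elliptic set. By the twisted Langlands classification, it is a combination of twisted characters of standard modules with the cuspidal support of $\pi$. Those induced from proper parabolic subgroups vanish on the elliptic set. So there is a $\theta$-stable tempered representation with this cuspidal support whose twisted character is nonzero on the elliptic set. By the description of elliptic tempered characters in terms of $R$-groups (\cite{Art1}, \cite[\S2]{MoWa}), it is a constituent of the representation induced from some $(M_1,\delta_1)$ that admits an element $\omega$ as in (a). Depth depends only on the cuspidal support \cite{MoPr}, which gives (c).
\end{proof}

\subsection{Choice of the extension}\

\begin{lem}\label{lem:gen}
There is a constant $c_0$, depending only on $p$ and the type of $G$, with the following property. Let $G$ be quasi-split and let $\delta$ be a discrete series of $M$. Let $\mc V$ be an $\mathbb F_p$-vector space of characters of $F^\times$, of dimension $\geq c_0$, whose nontrivial elements are ramified. Then $\mc V$ contains some $\eta\neq1$, whose field is not contained in $L$, such that
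\[
\prod\nolimits_{j=1}^{p-1}m_\beta(\delta,\eta^j;z)\approx1\quad\text{for all }\beta.
\]
For the field $E$ of $\eta$, Proposition \ref{prop:bc} with $\mc E=\{1\}$ then gives $\mu_\alpha(\pi,\cdot)\approx\mu_\alpha(\delta,\cdot)$ for all $\alpha$.
\end{lem}
\begin{proof}
After passing to a hyperplane we may assume that the field of $\mc V$ is linearly disjoint from $L$. Let $c(\eta)$ be the family of divisors of the $m_\beta(\delta,\eta;z)$. We view it as a vector in a Euclidean space in which the pairs $(\beta,\text{point})$ are orthonormal.

Let $\mc V'\subset\mc V$ be a subspace. Apply Proposition \ref{prop:bc} repeatedly along a tower that leads to the field of $\mc V'$, with $\mc E$ coming from $\mc V'$, and use Lemma \ref{lem:m}(c). We find that $\sum_{\eta\in\mc V'}c(\eta)$ is the family of divisors attached to one irreducible representation over that field. By Lemma \ref{lem:m}(d) its norm is at most a constant $B$, which depends only on the type of $G$.

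Now let $\mc V'$ be the kernel of a uniformly random linear form on $\mc V$. For distinct lines $l\subset\mc V$, the events $l\subset\mc V'$ are pairwise independent and have probability $1/p$. Computing the variance of $\sum_{\eta\in\mc V'}c(\eta)$ gives
\[
\frac{p-1}{p^2}\sum\nolimits_l\Big\|\sum\nolimits_{\eta\in l,\ \eta\neq1}c(\eta)\Big\|^2\leq B^2.
\]
The inner sums are integral vectors, so at most $p^2B^2$ of them are nonzero. If $\dim\mc V$ is large, one of them vanishes. The last claim follows from Lemma \ref{lem:m}(b).
\end{proof}

\section{Reduction to positive characteristic}

\begin{thm}\label{thm:model}
The representation $\sigma$ has a model.
\end{thm}
\begin{proof}
If $F$ has characteristic $p$, this is Proposition \ref{prop:fun}. Let $F$ be $p$-adic. Starting from $(M_0,\delta_0)=(M,\sigma)$, we apply Proposition \ref{prop:bc} repeatedly. This gives discrete series $\delta_i$ of decreasing Levi subgroups $M_i$, and elements $\omega_i$. We have $Y\subset Y_{M_i}$, and we restrict all $\mu$-functions to $Y$.

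\emph{Step 1: the quasi-split form and the residue field.} Case (I) gives $(M_1,\delta_1)$. Next we apply case (II) to the unramified extension of large prime degree $\ell$, and get $(M_2,\delta_2)$. Put $Q=q^\ell$. Fix a cocharacter $\kappa$ of $Y$ that pairs nontrivially with all nonzero weights of $Y$ on $\mf g^\vee$. By Lemma \ref{lem:m}(b), for large $\ell$ this base change replaces each rank one $\mu$-function $g$ that belongs to a root outside $M$ by $g^\sharp$, where
\[
g^\sharp(\chi^\ell)=\prod\nolimits_{\zeta^\ell=1}g(\chi\kappa(\zeta)).
\]
We take $\ell$ so large that $R_{q,a_\alpha,b_\alpha}(X_\alpha)^\sharp\approx R_{Q,a_\alpha,b_\alpha}(X_\alpha)$, that the nontrivial divisors of the $\mu$-functions of $\delta_1$ stay nontrivial, and that $\ell\geq c_0$.

All further extensions are totally ramified of degree $p$ and are chosen by Lemma \ref{lem:gen}. So they preserve $Q$ and the $\mu$-functions. To lighten the notation, $F$ and $L$ now denote the current fields.

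If $n\leq e_F$ is prime to $p$, there is a space $\mc V$ of dimension $\log_pQ\geq c_0$ whose nontrivial elements all have ramification break $n$. Indeed, $(1+\mf p^n)/(1+\mf p^{n+1})$ injects into $F^\times/F^{\times p}(1+\mf p^{n+1})$. The resulting extension $E$ has $v(\mf d_{E/F})=(1-1/p)(n+1)/e_F$.

\emph{Step 2: the splitting field.} Take $\rho_0$ from Proposition \ref{prop:close}. Choose a power $m$ of $p$ such that the $m$-th power of a matrix of level $\geq\rho_0/2$ has level $\geq2$. Put $\tau=\rho_0/(40m)$.

Let $u\geq0$ be the largest upper ramification break of $L/F$ divided by $e_F$, or $0$ if $L/F$ is tame. Then $v(\mf d_{L/F})\leq u+1/e_F$. By Herbrand's theorem, an extension with break $n$ replaces $u$ by a number that is at most
\[
\max\big(u/p,\ u-(1-1/p)n/e_F\big).
\]
We use extensions with $e_F/2\leq n\leq e_F$. Then $u$ and $1/e_F$ tend to $0$. After finitely many steps $u+4/e_F\leq\tau/4$, and this inequality persists under all later steps. So far we have not controlled the depth.

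\emph{Step 3: the depth.} Suppose that the current discrete series has depth $\rho>\rho_0$. Choose $n$ prime to $p$ with $\tau\leq n/e_F\leq2\tau$. As $mn<e_F$, the group $(1+\mf p)/(1+\mf p^{mn+1})$ is the same as for $\mathbb F_Q[[t]]$. It has a direct factor that is free of rank $\log_pQ$ over $\Z/pm$, generated by elements of level $n/e_F$. Let $\mc V$ consist of the $m$-th powers of the characters of this factor, extended trivially to the other factors of the standard decomposition of $F^\times/(1+\mf p^{mn+1})$.

Each nontrivial $\eta\in\mc V$ has break $n$. Its field $E$ lies in a cyclic extension $\tilde E/F$ of degree $pm$ with
\[
d=v(\mf d_{\tilde E/F})\leq(mn+1)/e_F<\rho_0/10.
\]
Let $r$ be the least element of $e_F^{-1}\Z$ with $r\geq\rho$. Then $s\geq r-d>\rho_0/2$, so \eqref{eq:hyp} holds. Since $v(\mf d_{E/F})\geq\tau/2$, Proposition \ref{prop:bc}(c) bounds the new depth by
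\[
\rho-\tau/2+u+4/e_F\leq\rho-\tau/4.
\]
After finitely many steps we reach a pair $(M_N,\delta_N)$ of depth at most $\rho_0$.

\emph{Step 4: the model.} Proposition \ref{prop:close} transfers $\delta_N$ to a discrete series $\delta'$ over a function field. Proposition \ref{prop:temp} attaches data $(Q,\mf h,\Phi,h)$ to $\delta'$. By \eqref{eq:mult} and Proposition \ref{prop:fun}(a), they satisfy (M1) for $Y$. This already proves Theorem \ref{thm:C}.

To prove (M2), fix $\alpha\in\Sigma_{\mc O,\mu}$. For a root $\alpha'$ of $A_{M_i}$ whose restriction to $A_M$ lies in $\R_{>0}\alpha$, let $g_{i,\alpha'}$ be the restriction of $\mu_{\alpha'}(\delta_i,\cdot)$ to $Y$, with $\sharp$ applied if $i\leq1$. Up to $\approx$, each $g_{i,\alpha'}$ is the product of the functions $g_{i+1,\alpha''}$ with $\alpha''$ above $\alpha'$. So it is the part of $D_\alpha$ that comes from a subspace of $\mf n_\alpha$ stable under $Y$, $\Phi$ and $SL_2$. For fixed $i$ these subspaces form a direct sum. The proof of Lemma \ref{lem:tile} shows that the divisor of $g_{i,\alpha'}$ determines the union of the tiles of its subspace. Tiles do not overlap, so no nontrivial divisor occurs for two different roots $\alpha'$.

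We claim that for every $i$ exactly one $g_{i,\alpha'}$ has a nontrivial divisor, and that this $\alpha'$ lies on the line $\R\alpha\subset\mf a_M^*\subset\mf a_{M_i}^*$. Suppose that this holds for $i$. The element $\omega_{i+1}$ fixes $\delta_{i+1}$ and $Y$, and permutes the roots $\alpha''$ above $\alpha'$. So $g_{i+1,\omega_{i+1}\alpha''}\approx g_{i+1,\alpha''}$. If this divisor is nontrivial, it follows that $\omega_{i+1}$ fixes $\alpha''$. Then $\alpha''\in\mf a_{M_i}^*$ by Proposition \ref{prop:bc}(a), and hence $\alpha''\in\R_{>0}\alpha'$. This proves the claim.

Thus there is a root $\alpha'\in\R_{>0}\alpha$ of $A_{M_N}$ such that $\mu_{\alpha'}(\delta',\cdot)$ restricts on $Y$ to $R_{Q,a_\alpha,b_\alpha}(X_\alpha)$, up to $\approx$. It has a simple pole at $\chi Q^{a_\alpha(\chi)\nu_\alpha}$ whenever $a_\alpha(\chi)>0$. Now (M2) follows from Proposition \ref{prop:fun}(b).
\end{proof}

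\section{Hecke algebra parameters for simple groups}\label{sec:par}

We fix a model for $\sigma$. The rest of the proof is Lie theory.

\subsection{Integrality}\

\begin{prop}\label{prop:int}
For $\alpha\in\Sigma_{\mc O,\mu}$, the label $\lambda(\alpha)$ is the number of irreducible summands of the $SL_2$-module $\mf n_\alpha$, and $2a_\alpha\in\Z$. In particular $\lambda(\alpha)$ and $\lambda^*(\alpha)$ are integers.
\end{prop}
\begin{proof}
Decompose $\mf n_\alpha$ into summands $V_j\otimes\beta$ on which $\Phi$ is a scalar $y$. In additive notation write $X_\alpha=t_\beta\beta$. The summand contributes a tile of length $t_\beta$ exactly for the unitary $\chi$ with $\beta(\chi)=y^{-1}$. By Lemma \ref{lem:tile}, all these $\chi$ satisfy $X_\alpha(\chi)=\pm1$. So $2X_\alpha$ is an integer multiple of $\beta$, and $2t_\beta\in\Z$. As $a_\alpha$ is a sum of lengths of tiles, $2a_\alpha\in\Z$.

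Choose a cocharacter $\kappa$ of $Y$ with $t=\langle X_\alpha,\kappa\rangle>0$, and add up the lengths of the tiles for all $\chi=\kappa(z)$ with $|z|=1$. By Lemma \ref{lem:tile} the total is $t(a_\alpha+b_\alpha)$. On the other hand, each summand occurs for $t/t_\beta$ values of $z$, and so contributes $t$. This gives the formula for $\lambda(\alpha)$. Finally, $\lambda^*(\alpha)=2a_\alpha-\lambda(\alpha)$.
\end{proof}

This proves Theorem \ref{thm:B} for components of rank one and for simply laced components.

\subsection{Rank one subalgebras}\

Fix $\alpha$ and a unitary $\chi$ with $a=a_\alpha(\chi)>0$. Write $\nu=\nu_\alpha$ and $\mf l_\alpha(\chi)=\mf n^-\oplus\mf l_0\oplus\mf n$. Here $\mf l_0=\mf h^{Y,\Phi}$ does not depend on $\alpha$ or $\chi$.

\begin{lem}\label{lem:one}
\textup{(a)} $\mf l_0$ is a maximal Levi subalgebra of $\mf l_\alpha(\chi)$. Both $\mf n$ and $\nu$ lie in one simple ideal $\mf s$ of $\mf l_\alpha(\chi)$. The elements of $Z(\mf l_0)$ orthogonal to $\nu$ act trivially on $\mf n$.

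\textup{(b)} Let $\beta$ be the simple root of $\mf s$ outside $\mf l_0$, and call $\beta(a\nu)$ its \emph{value}. If $\mf n$ is abelian, then the value is an integer $c$, $\dim\mf n=c^2$, and $\beta$ is fixed by the opposition involution of $\mf s$.
\end{lem}
\begin{proof}
(a) Put $y=h/2+a\nu$. Consider a summand of $\mf n$ on which $\nu$ has weight $w$, with tile $[u,u+1/w]$. The lowest weight of $y$ on it is $w(a-u)$. This is at least $1$, with equality only for the last tile. Let $E_\beta$ be the lowest weight vector of that last summand. With $\mf l_0(i)$ the $i$-eigenspace of $h/2$, the $0$-eigenspace of $y$ is $\mf l_0(0)$ and its $1$-eigenspace is $\mf l_0(1)\oplus\C E_\beta$.

Choose positive roots such that $y$ is dominant and the roots in $\mf n$ are positive. By (M2) and Dynkin's theorem, every simple root takes a value $\leq1$ on $y$. So the root $\beta$ of $E_\beta$ is the only simple root in $\mf n$. Hence $\mf l_0$ is a maximal Levi subalgebra, and $\mf n$ lies in one simple ideal $\mf s$.

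The nilpositive elements of the triples with neutral element $2y$ form the open orbit of the centralizer of $y$ in its $1$-eigenspace. Likewise $N_0$ lies in the open orbit in $\mf l_0(1)$. So, after scaling $E_\beta$, we may take $N=N_0+E_\beta$ as nilpositive element. Then
\[
h+2a\nu=[N_0,N']+[E_\beta,E_{-\beta}]\quad\text{with }N'\in\mf l_0,\ E_{-\beta}\in\mf n^-.
\]
Let $\mf c$ be the centralizer of the $SL_2$ in $\mf l_0$. It acts on $E_\beta$ by a character, which we also call $\beta$. Pairing the above identity with $x\in\mf c$ shows that $(\nu,x)$ is a fixed nonzero multiple of $\beta(x)$. So $\mf c\cap\nu^\perp$ kills $E_\beta$. In particular $Z(\mf l_0)\cap\nu^\perp$ kills $\mf n$. By dimension it is the centre of $\mf l_\alpha(\chi)$, and therefore $\nu\in\mf s$.

(b) Now all tiles have the same length, so $\mf n=V_0\oplus V_2\oplus\dots\oplus V_{2c-2}$, where $c$ is the value of $\beta$. Let $x\in\mf c\cap\nu^\perp$ be semisimple. It commutes with $N$ and $y$, hence with the whole triple. So the weights of $y$ on each eigenspace of $x$ are symmetric about $0$. This also holds on the eigenspaces of $x$ in $\mf l_0$. It follows that the eigenspaces of $x$ in $\mf n$ for the eigenvalues $w$ and $-w$ have the same $y$-weights, and so are isomorphic $SL_2$-modules. As $\mf n$ is multiplicity free, they vanish for $w\neq0$.

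Thus the reductive algebra $\mf c\cap\nu^\perp$ acts trivially on $\mf n$. The bracket of the $SL_2$-invariant vectors in $\mf n$ and $\mf n^-$ lies in $\mf c$ and is orthogonal to $\mf c\cap\nu^\perp$. So it is a nonzero multiple of $\nu$. Hence $\nu$ is conjugate to $-\nu$ in $\mf s$.
\end{proof}

For a Levi subalgebra $\mf{gl}_d\times\mf{so}_m$ or $\mf{gl}_d\times\mf{sp}_m$, let $\epsilon$ be the weight of the centre of $\mf{gl}_d$ on its standard module $U$. Its value is $\epsilon(a\nu)$.

\begin{lem}\label{lem:cl}
If $\mf s$ is classical, one of the following holds, for an integer $c\geq0$.
\begin{itemize}
\item[(A$_d$)] $\mf s=\mf{sl}_{2d}$, and $\beta$ is the middle root and has value $d$.
\item[(O)] The Levi subalgebra is $\mf{gl}_1\times\mf{so}_m$ with $m=c^2$, and $\epsilon$ has value $c$.
\item[(C)] The Levi subalgebra is $\mf{gl}_1\times\mf{sp}_m$ with $m=c(c+1)$, and $\epsilon$ has value $c+1/2$.
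\item[(S)] The Levi subalgebra is $\mf{gl}_2\times\mf{so}_m$ with $2m=c(c+1)$, and $\epsilon$ has value $c+1/2$.
\end{itemize}
\end{lem}
\begin{proof}
Type $A$ follows from Lemma \ref{lem:one}(b). Otherwise $\mf n=(U\otimes W)\oplus U^{(2)}$, where $\dim W=m$, and $U^{(2)}$ is $\Lambda^2U$ for $\mf{so}$ and $\mr{Sym}^2U$ for $\mf{sp}$. Rescale the tiles so that those of $U\otimes W$ have length $1$. A summand $V_j$ of $U^{(2)}$ then has tile $[j/4,j/4+1/2]$. By Lemma \ref{lem:tile}, $U^{(2)}$ is multiplicity free, and its highest weights $j_1<j_2<\cdots$ satisfy
\[
j_1\equiv0,\qquad j_{i+1}\equiv j_i+2\pmod4.
\]
In particular they are even, so the highest weights of $U$ all have the same parity. Hence either $V_u^{(2)}=V_0\oplus V_4\oplus\cdots$ for all summands $V_u$ of $U$, or $V_u^{(2)}=V_2\oplus V_6\oplus\cdots$ for all of them. The second sum is empty for $\Lambda^2V_0$.

In the first case $U$ is irreducible, because $V_0$ occurs only once, and the congruences force $U^{(2)}=V_0$. So $U=V_1$ for $\mf{so}$ and $U=V_0$ for $\mf{sp}$. In the second case, suppose that $V_u^{(2)}\neq0$ for some summand. Then $V_2$ occurs in $U^{(2)}$, so $V_0$ must occur too, and $U$ contains some $V_{u'}$ twice. Then $V_{u'}^{(2)}$ occurs twice in $U^{(2)}$, and so does $V_u$ if $V_{u'}^{(2)}=0$. This is a contradiction. So we are in type $\mf{so}$ with $U$ trivial, and $\dim U\leq2$.

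If $U^{(2)}=0$, we get (O) from Lemma \ref{lem:one}(b). Otherwise $U^{(2)}=V_0$ gives the tile $[0,1/2]$. Then $U\otimes W=V_1\oplus V_3\oplus\dots\oplus V_{2c-1}$, which is (C) or (S).
\end{proof}

\subsection{Components of higher rank}\

\begin{thm}\label{thm:class}
On an irreducible component $\Sigma$ of $\Sigma_{\mc O}^\vee$ of rank $n\geq2$, the labels are a positive integer multiple of an entry of Table \ref{tab}.
\end{thm}
\begin{proof}
By Proposition \ref{prop:int} it suffices to determine the ratios of the labels.

\emph{The coloured diagram.} Let $\mf a$ be the real span of the $\nu_\alpha$ with $X_\alpha\in\Sigma$. Apply Lemma \ref{lem:one} with $\chi=1$. Each $\nu_\alpha$ lies in a simple ideal of $\mf h^\Phi$, hence in the sum of one $\Phi$-orbit of simple ideals of $\mf h$. That sum contains $\mf n_{\alpha'}$ whenever $\alpha'$ is not orthogonal to $\alpha$. As $\Sigma$ is irreducible, one such sum $\mf h_1$ contains $\mf a$ and all $\mf n_\alpha$ with $X_\alpha\in\Sigma$. These spaces generate $\mf h_1$, because they generate a $\Phi$-stable ideal.

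By Lemma \ref{lem:one}(a), an element of $Z(\mf l_0\cap\mf h_1)$ orthogonal to $\mf a$ kills $\mf n_\alpha^{\Phi\chi}$ for all these $\alpha$ and all unitary $\chi$. So it is central in $\mf h_1$, and therefore zero. Thus $Z(\mf l_0\cap\mf h_1)=\mf a\otimes\C$.

Let $\mf t\supset\mf a$ be the real form of a Cartan subalgebra of $\mf h_1^\Phi$. The pair $(\mf h_1,\Phi)$ determines an irreducible affine root system on $\mf t$, whose diagram is a twisted or untwisted affine Dynkin diagram \cite[Chapter 8]{Kac}. The roots of the fixed algebra of $\Phi\exp(2\pi ix)$ are the gradients of the affine roots that vanish at $x$. By the above, $\mf a$ is an intersection of root hyperplanes. By Lemma \ref{lem:tile}, the other hyperplanes cut out on $\mf a$ the affine reflection arrangement
\[
\langle X_\alpha,x\rangle\in\Z,\qquad\text{and}\qquad\langle X_\alpha,x\rangle\in\tfrac12+\Z\ \text{ if }b_\alpha>0\qquad(X_\alpha\in\Sigma).
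\]
Choose an alcove of $\mf t$ having a facet that is open in $\mf a$ and has $0$ as a vertex. Colour a node black if its affine root vanishes on $\mf a$, and white otherwise. There are $n+1\geq3$ white nodes, and they correspond to the walls of an alcove in $\mf a$.

The \emph{piece} of a white node is its connected component in the diagram formed by that node and the black nodes. It is the diagram of an algebra $\mf s$ as in Lemma \ref{lem:one}, with the white node as $\beta$. If $X_\alpha=t\beta$ on $\mf a$, the number $a_\alpha$ or $b_\alpha$ that belongs to the wall is $t$ times the value of $\beta$.

When $\Sigma$ has type $B_n$ or $C_n$, we use coordinates in which it contains the roots $x_i\pm x_j$, and we call their label $k$. We let $a$ and $b$ be the parameters of $x_n$. In type $C_n$ this means that $a=b$ is half the label of $2x_n$. For $n=2$ there can be two such descriptions. They differ by the exchange of $B_2$ and $C_2$, under which Table \ref{tab} is stable, so either may be used.

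\emph{Classical diagrams.} In type $\tilde A$ the system $\Sigma$ is simply laced. In the other classical diagrams, the white nodes separate $n$ blocks $\mf{gl}_{d_i}$ and two end blocks $\mf{so}_m$ or $\mf{sp}_m$, possibly with $m=0$. Let $\epsilon_i$ be the coordinate on $\mf a$ given by the $i$-th block. By Lemma \ref{lem:cl}, all $d_i$ equal one number $d\leq2$, and $\epsilon_i-\epsilon_{i+1}$ has value $d$.

If $d=1$, each end is of type (O) or (C), or is a fork without a root proportional to $\epsilon_i$. If $d=2$, both ends are of type (S). The $x_i$ are one common multiple of the $\epsilon_i$. So, unless $\Sigma$ is simply laced, $(k,a,b)$ is proportional to $(d,a',b')$, where $a',b'\in\frac12\Z$ if $d=1$, and $a',b'\in\frac12+\Z$ if $d=2$. In both cases $2(a\pm b)\in k\Z$. Divide the integers $k,a+b,a-b$ by $k$ if $k$ is odd, and by $k/2$ if $k$ is even. The result lies in row $B_n$ or row $C_n$.

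\emph{Exceptional pieces do not occur.} A piece misses at least two nodes, so an exceptional piece could only be $E_6$ or $E_7$, inside $\tilde E_7$ or $\tilde E_8$. Suppose that the white node $i$ has piece $E_l$, in Bourbaki's numbering. The neighbouring node $l+1$ is white. In $\tilde E_8$ the next node is white as well. For $l=7$ this holds because there are three white nodes. For $l=6$ it holds because otherwise the last node would be white with piece $A_2$, against Lemma \ref{lem:cl}.

So node $l+1$ is an end of its piece, which has type $A$, $D_6$ or $D_7$. By Lemma \ref{lem:cl} that piece is $A_1$, and hence $i=l$. Then $\mf n$ is abelian. For $E_6$ the node is not fixed by the opposition involution, and for $E_7$ we have $\dim\mf n=27$. Both contradict Lemma \ref{lem:one}(b).

\emph{Exceptional diagrams with a multiple bond.} In $\tilde G_2$ and $D_4^{(3)}$ all three nodes are white. The diagrams $\tilde F_4$ and $E_6^{(2)}$ are chains with nodes $0,\dots,4$ and a double bond between $2$ and $3$. At most two nodes are black. By Lemma \ref{lem:cl}, the possible pieces are $A_1$, $A_3$ or $B_3$ with the middle node white, and $B_2$ with the short root white.

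So the black nodes are not adjacent, and a white node joined to a black node by a simple bond has a second black neighbour. Either all nodes are white, or the black nodes are $0$ and $2$ and the root $3$ is short. In the latter case the white nodes form a diagram $\tilde C_2$ with middle node $3$, of value $3/2$. The end nodes $1$ and $4$ have values $2$ and $1$. On $\mf a$, the squared length of each end root is twice that of the middle root. Hence $(k,a,b)$ is proportional to $(3/2,1,1/2)$, which gives the labels $(3,3,1)$ on $B_2$.

\emph{The diagrams $\tilde E_l$.} These are trees with three legs, of $p_1-1,p_2-1,p_3-1$ nodes, where $(p_1,p_2,p_3)$ is $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. By Lemma \ref{lem:cl}, a piece is of type (A$_d$), or it is $D_5$ or $D_7$ with the white node next to the end of its long leg.

Suppose that the branch node is black. Then each leg is entirely black, or its first white node is followed by a black one. In $\tilde E_6$, three white nodes leave only the colouring in which exactly the neighbours of the branch node are white. Then $\Sigma$ has type $A_2$. In $\tilde E_7$ and $\tilde E_8$ the short leg is black. Each of the other legs has a white node, because there is no piece of type $E$. Let $u$ and $u'$ be the numbers of black nodes between the branch node and these first white nodes. If $u\geq2$ or $u'\geq2$, one piece has type $E$, and if $u=u'=1$, the pieces contain $D_6$ with the white node in a forbidden position. The remaining options are $u=u'=0$ in $\tilde E_7$ and $\{u,u'\}=\{0,1\}$ in $\tilde E_8$. In both, the two pieces cover the whole diagram, so there are only two white nodes.

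Suppose that the branch node is white. Its piece is of type (A$_d$). If $d=1$, all nodes are white and $\Sigma$ is simply laced. If $d>1$, one leg is entirely white. On each of the other two legs exactly every $d$-th node is white, and $d$ divides the corresponding $p_i$. On $\mf a$, a white node of type (A$_1$) has squared length $2$ and value $1$, and one of type (A$_d$) has squared length $2/d$ and value $d$. With at least three white nodes, the options are:
\begin{itemize}
\item $d=3$ in $\tilde E_6$ or $\tilde E_8$, and $\Sigma$ has type $G_2$;
\item $d=2$ on the legs $(2,4)$ of $\tilde E_7$ or the legs $(2,6)$ of $\tilde E_8$, and $\Sigma$ has type $F_4$;
\item $d=2$ on the legs $(4,4)$ of $\tilde E_7$, and the white nodes form a diagram $\tilde B_3$.
\end{itemize}
In the last case $(k,a,b)$ is proportional to $(2,1/2,0)$, which gives the labels $(4,1,1)$ on $B_3$.

\emph{Types $F_4$ and $G_2$.} Put $r=2$ for $F_4$ and $r=3$ for $G_2$. In all the colourings found above, the white roots on $\mf a$ have squared lengths in the ratio $r:1$. The long ones have value $1$, and the short ones have value $1$ or $r$. The simple roots $X_\alpha$ are positive multiples of white roots, and their squared lengths are also in the ratio $r:1$. So either all these multiples are equal, or those of the short white roots are $r$ times the others, in which case long and short are exchanged. Hence $(\lambda(\text{long}),\lambda(\text{short}))$ is proportional to $(1,1)$, $(1,r)$, $(r,1)$ or $(r^2,1)$.
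\end{proof}

Together with the reductions in Section \ref{sec:mu}, Theorem \ref{thm:model}, Proposition \ref{prop:int} and Theorem \ref{thm:class} prove Theorem \ref{thm:B}.

\end{document}
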